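\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{thm}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\red}{\mathrm{red}}

\begin{document}
\title[A theme of Deligne in characteristic $p$]{A theme of Deligne in characteristic $p$: incompressible categories and uniqueness of fibre functors}
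\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 18M05; Secondary 13A50, 20G05}

\begin{abstract}
Let $\cD$ be a symmetric tensor category over an algebraically closed field. It is called incompressible if every tensor functor out of it is an embedding. In positive characteristic, such categories take over the role of super vector spaces in Deligne's theorem. Coulembier, Etingof and Ostrik conjectured that a tensor functor into an incompressible category is unique up to isomorphism, and that its existence passes to quotients. We prove this for all categories of moderate growth. We also show that these incompressible categories are maximally nilpotent. This covers the higher Verlinde categories $\Ver_{p^n}$ for every prime $p$. It follows that a single category receives an essentially unique tensor functor from every symmetric tensor category of moderate growth, that Hilbert's basis theorem holds in all such categories, and that Haboush's theorem holds in the finite ones in characteristic $p$. The method, which resembles one of Parshall and Scott, is to kill a cohomological obstruction by tensoring with an auxiliary object.
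\end{abstract}
\maketitle

\section{Introduction}

Let $\cC$ be a symmetric tensor category over an algebraically closed field $k$ of characteristic $p\geq0$. Assume $\cC$ has moderate growth, i.e., the length of $X^{\otimes n}$ grows at most exponentially in $n$, for each object $X$. When $p=0$, Deligne \cite{De2} proved that $\cC$ has a tensor functor to super vector spaces, and this functor is unique up to isomorphism. When $p>0$, more targets are needed. Benson, Etingof and Ostrik \cite{BEO}, and independently Coulembier \cite{Co1}, constructed a chain $\Ver_p\subset\Ver_{p^2}\subset\cdots$ of categories from tilting modules for $SL_2$; the case $p=2$ goes back to \cite{BE}. These categories and their union $\Ver_{p^\infty}$ are {\it incompressible} \cite{BEO}: every tensor functor out of them is an embedding. The central conjecture of the subject \cite{BEO}, \cite{CEO2} has two halves. A tensor functor $\cC\to\Ver_{p^\infty}$ should exist, and it should be unique.

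Coulembier, Etingof and Ostrik \cite{CEO2} showed that $\cC$ always has a tensor functor to {\it some} incompressible category. To study uniqueness, they introduced the following conditions on a tensor category $\cD$.
\begin{itemize}
\item $\cD$ is {\it subterminal} if any two tensor functors $\cT\to\cD$ are isomorphic.
\item $\cD$ is {\it Bezrukavnikov} if, whenever $\cT$ has a tensor functor to $\cD$, so does every quotient of $\cT$.
\item $\cD$ is {\it maximally nilpotent} if, for $n\gg0$, we have $\Sym^nL=0$ for each simple $L\not\cong\one$, and $z^n:\one\to\Sym^nX$ vanishes for each non-split monomorphism $z:\one\to X$. (Here $n$ depends on $L$ or $z$.)
\item $\cD$ is {\it geometrically reductive} if, for each nonzero $X\to\one$, the induced map $\Sym^nX\to\one$ splits for some $n>0$.
\end{itemize}
They conjectured that incompressible categories are subterminal and Bezrukavnikov. We prove the following result.

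\begin{thm}\label{Main}
(a) Every incompressible category of moderate growth is maximally nilpotent, geometrically reductive, subterminal and Bezrukavnikov. In particular, this holds for $\Ver_{p^n}$, for all primes $p$ and all $1\leq n\leq\infty$.

(b) There is a tensor category $\cV$ of moderate growth such that every tensor category of moderate growth has, up to isomorphism, exactly one tensor functor to $\cV$. The incompressible categories of moderate growth are, up to equivalence, the tensor subcategories of $\cV$.
\end{thm}

Thus the uniqueness half of the central conjecture is true. The existence half becomes the assertion that $\cV=\Ver_{p^\infty}$, and we do not prove it. Several of its expected consequences can nevertheless be obtained now.

\begin{thm}\label{Second}
Let $A$ be a finitely generated commutative algebra in a tensor category $\cC$ of moderate growth.

(a) $A$ is noetherian.

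(b) If $p>0$ and $\cC$ is finite, then $\cC$ is geometrically reductive, and the algebra $\Hom(\one,A)$ of invariants is finitely generated.
\end{thm}

The closest earlier work is \cite{CEO2}. There, maximal nilpotence and geometric reductivity are used as sufficient conditions for subterminality, and are verified for $\Ver_{2^n}$. It is also shown there that $\Ver_p$ is Bezrukavnikov. Frobenius exact categories of moderate growth fibre uniquely over $\Ver_p$, by \cite{CEO1}, which extends Ostrik's theorem \cite{Os}. The prototype of Theorem \ref{Second} is Venkatesh's theorem \cite{Ve} for categories fibred over $\Ver_p$. Coulembier \cite{Co2} developed commutative algebra in categories which fibre over a maximally nilpotent, geometrically reductive one. By Theorem \ref{Main}, moderate growth already implies this hypothesis. To our knowledge, maximal nilpotence and subterminality were open even for $\Ver_{p^n}$ with $p$ odd.\footnote{We recall a recent preprint of Coulembier which proves geometric reductivity of $\Ver_{p^n}$ and reduces further conjectures on geometric reductivity to other conjectures. We have not been able to consult it. We claim no priority for that property of $\Ver_{p^n}$, nor for the deduction of Theorem \ref{Second} from maximal nilpotence.}

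The method resembles one of Parshall and Scott \cite{PS}. They wish to extend a module from a normal subgroup scheme $N$ to a group $G$, and meet an obstruction in $H^2(G/N,J)$. They do not show that it vanishes. Instead, they tensor with an inclusion $k\to\End_k(Y)$, where $Y$ is built from Steinberg modules, after which it does vanish. Our obstruction is the class in $\Ext^1_A$ which prevents a presentation of a module over a commutative algebra $A$ from splitting. Lemma \ref{kill} kills it by tensoring with a nonzero map $A\to Y_0\otimes Y_1^*\otimes A$. No Steinberg modules are available, and the $Y_i$ are tensor powers of the terms of the presentation. When $A$ is a domain, such a map is generically a monomorphism. So every module is generically flat, and the modules at the generic point form a new tensor category. An incompressible category leaves no room for this, and hence it has only the obvious domains.

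Other ingredients also have antecedents. Linear relations among permutations of tensor factors are basic in \cite{De2} and \cite{CEO1}, and Etingof and Penneys \cite{EP} use relations of this kind to prove rigidity in semisimple braided categories. In characteristic $0$, O'Sullivan \cite{OS} obtains abelian tensor categories by dividing out torsion. For simple algebras in a finite tensor category, the flatness statement corresponds to the exactness theorem of Coulembier, Stroi\'nski and Tubbenhauer \cite{CST}.

Section 2 assembles standard material. Section 3 contains the proofs. Its main results are Theorems \ref{nilpotent} and \ref{equivalent}, and Theorem \ref{Second}(b) is obtained in a more general form as Theorem \ref{haboush}. Section 4 gives some examples and comments.

\medskip
\begin{center}{\bf Notation}\end{center}
\medskip

A {\it tensor category} is an essentially small, $k$-linear, abelian, rigid symmetric monoidal category with $\End(\one)=k$, in which each object $X$ has finite length $\ell(X)$. It is {\it finite} if it has a projective generator. A {\it tensor functor} is $k$-linear, exact and symmetric monoidal, and hence faithful. Isomorphisms of tensor functors are monoidal.

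A {\it tensor subcategory} is a full subcategory containing $\one$ and closed under finite sums, tensor products, duals and subquotients. An {\it embedding} is a tensor functor which is an equivalence onto a tensor subcategory. We call $\cT'$ a {\it quotient} of $\cT$ if there is a tensor functor $F:\cT\to\cT'$ such that every object is a subquotient of some $F(X)$. A tensor category is {\it finitely generated} if some object lies in no proper tensor subcategory.

An {\it algebra in $\cC$} is a commutative, associative, unital algebra in $\Ind\cC$. Objects of $\cC$ are called {\it finite} objects of $\Ind\cC$. An algebra is {\it finitely generated} if it is a quotient of $\Sym X$ with $X$ finite. A nonzero algebra is a {\it domain} if products of nonzero subobjects (equivalently, of nonzero ideals) are nonzero. It is {\it simple} if it has no nonzero proper ideal. Vector spaces are identified with sums of copies of $\one$, and algebras of this form are called {\it ordinary}. Finally, $\Gamma(M)=\Hom(\one,M)$, viewed as a subobject of $M$.

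\section{Preliminaries}

None of the facts in this section is new. We include the proofs which are short.

\subsection{Permutations and lengths}
The group algebra $kS_n$ acts on $X^{\otimes n}$. The following lemma is in the style of \cite{De2}, \cite{CEO1}.

\begin{lem}\label{length}
(a) If $\cC$ has moderate growth and $X\in\cC$, then $kS_n$ does not act faithfully on $X^{\otimes n}$, for $n\gg0$.

(b) Let $Y$ be an object of a $k$-linear, abelian, rigid symmetric monoidal category with simple unit. If $kS_n$ does not act faithfully on $Y^{\otimes n}$, then $Y$ has length less than $n$.

(c) A quotient of a tensor category of moderate growth has moderate growth.
\end{lem}

\begin{proof}
We have $\dim\End(X^{\otimes n})\leq\ell((X\otimes X^*)^{\otimes n})\leq c^n$, for some positive integer $c$. This proves (a).

In (b), the tensor product is exact. Also, a product of nonzero objects is nonzero, because $\one$ embeds in $Z\otimes Z^*$ when $Z\neq0$. Suppose $Y$ has a filtration with $n$ nonzero quotients $Y_1,\dots,Y_n$. An element $\sum a_\sigma\sigma$ which kills $Y^{\otimes n}$ also kills the associated graded object $(\bigoplus Y_i)^{\otimes n}$. The permutations carry the nonzero summand $Y_1\otimes\cdots\otimes Y_n$ isomorphically onto $n!$ different summands. So all $a_\sigma$ vanish.

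For (c), let $F$ be the quotient functor, take $X$ and $c$ as above, and put $m=3c^n$. Then $m!>(m/3)^m=c^{nm}\geq\dim\End((X^{\otimes n})^{\otimes m})$. By (b), $\ell(F(X)^{\otimes n})<3c^n$.
\end{proof}

\subsection{Dualizable objects}

\begin{lem}\label{dual}
In an abelian symmetric monoidal category with exact tensor product, kernels and cokernels of morphisms between dualizable objects are dualizable.
\end{lem}

\begin{proof}
Let $g:U\to V$ be such a morphism, and put $N=\coker g$, $N'=\ker g^*$. The evaluation of $V$ induces a pairing $N'\otimes N\to\one$, and hence maps
$$\Hom(Z,Y\otimes N')\longrightarrow\Hom(Z\otimes N,Y),$$
for all $Y,Z$. By exactness, these are the maps induced on kernels by the corresponding bijections for $V$ and $U$. So they are bijective, and $N$ and $N'$ are dual. Applying this to $g^*$ takes care of $\ker g$.
\end{proof}

\subsection{Lifting invariants}

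\begin{lem}\label{lift}
Let $p>0$, let $N$ be a nilpotent ideal of an algebra $A$, and let $f\in\Gamma(A/N)$. Then $f^q$ lifts to $\Gamma(A)$, for some power $q$ of $p$.
\end{lem}

\begin{proof}
We may assume $N^2=0$. The obstruction to lifting $f$ is the class $\delta(f)\in\Ext^1(\one,N)$ of the pull-back $Y_f=A\times_{A/N}\one$. The object $(Y_f\otimes Y_g)/(N\otimes N)$ is an extension of $\one$ by $N\oplus N$, with class $(\delta(f),\delta(g))$. Multiplication maps it to $Y_{fg}$, inducing $(g,f):N\oplus N\to N$. Thus $\delta(fg)=g\delta(f)+f\delta(g)$, and so $\delta(f^p)=0$.
\end{proof}

\subsection{Tensor functors}\label{functors}
We use the following theorem of Coulembier, Etingof and Ostrik.

\begin{thm}[\cite{CEO2}]\label{compress}
Every tensor category of moderate growth has a tensor functor to an incompressible category of moderate growth.
\end{thm}

We also need some Tannakian formalism from \cite[\S\S5, 8]{De1}. Two tensor categories have a Deligne product $\cT\boxtimes\cT'$, which is a tensor category containing both. Tensor functors $G:\cT\to\cD$ and $F:\cT'\to\cD$ give a tensor functor $\cT\boxtimes\cT'\to\cD$ with $X\boxtimes Y\mapsto G(X)\otimes F(Y)$. The simple objects of $\cT\boxtimes\cT'$ are the $L\boxtimes L'$ with $L,L'$ simple, so moderate growth passes to the product.

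Given tensor functors $F,G:\cT\to\cD$, the coend
$$O(F,G)=\int^{X\in\cT}G(X)^*\otimes F(X)$$
is an algebra in $\cD$. Its homomorphisms to an algebra $R$ correspond to the $R$-linear monoidal isomorphisms $F\otimes R\to G\otimes R$. The algebra $O(F,F)$ is a Hopf algebra, and $F$ lifts to a fully faithful monoidal functor from $\cT$ to $O(F,F)$-comodules in $\cD$ \cite[8.17]{De1}.

\begin{lem}\label{coend}
The algebra $O(F,G)$ is nonzero. It is finitely generated if $\cT$ is finitely generated, and it is a finite object if $\cT$ is finite.
\end{lem}

\begin{proof}
The ind-object $\int^XX^*\boxtimes X$ is nonzero, since its image $\int^XX^*\otimes X$ in $\Ind\cT$ maps onto $\one$ by evaluation. It is carried to $O(F,G)$ by a faithful exact functor, so $O(F,G)\neq0$.

Let $c(X)$ be the image of $G(X)^*\otimes F(X)$ in $O(F,G)$. Then $c(X\oplus Y)=c(X)+c(Y)$ and $c(X\otimes Y)=c(X)c(Y)$. Since $F$ and $G$ are exact, $c(Y)\subseteq c(X)$ when $Y$ is a subquotient of $X$. So $c(X\oplus X^*)$ generates $O(F,G)$ if $X$ generates $\cT$, and $c(P)=O(F,G)$ if $P$ is a projective generator.
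\end{proof}

\section{Main results}

The first lemma is our counterpart of the Steinberg module lemma in \cite[\S2.5]{PS}. Everything else depends on it. A {\it finite free} module over an algebra $A$ is one of the form $X\otimes A$, with $X$ finite. Given $u:W\to A$ and an $A$-module $M$, {\it multiplication by $u$} means the composite $W\otimes M\to A\otimes M\to M$.

\begin{lem}\label{kill}
Let $A$ be a nonzero algebra in a tensor category $\cC$ of moderate growth. Let $g:E_1\to E_0$ be a morphism of finite free $A$-modules, with image $\iota:J\hookrightarrow E_0$. Then there are an object $W\in\cC$, a nonzero morphism $u:W\to A$, and an $A$-linear map $r:W\otimes E_0\to J$, such that $r\circ(1_W\otimes\iota)$ is multiplication by $u$.

In other words, the class of $0\to J\to E_0\to\coker g\to0$ is killed by the map
$$\Ext^1_A(\coker g,J)\longrightarrow\Ext^1_A(\coker g,W^*\otimes J)$$
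induced by $u$.
\end{lem}

\begin{proof}
Write $E_i=X_i\otimes A$. In this proof, tensor products of $A$-modules and of their morphisms are taken over $A$. Consider the linear maps
$$kS_m\longrightarrow\Hom_A(E_1^{\otimes m},E_0^{\otimes m}),\qquad a\mapsto a\circ g^{\otimes m}.$$
This map is injective for $m=0$, since $A\neq0$. By Lemma \ref{length}(a), it is not injective for large $m$. Choose $n\geq0$ so that it is injective for $m=n$ but not for $m=n+1$. Let $a=\sum a_\sigma\sigma\in kS_{n+1}$ be a nonzero element of the kernel. After multiplying $a$ on the left by a permutation, we can assume that the identity has a nonzero coefficient. Regard $S_n$ as the stabilizer of $n+1$, and put
$$v=\sum_{\sigma\in S_n}a_\sigma\,\sigma\circ g^{\otimes n}:E_1^{\otimes n}\longrightarrow E_0^{\otimes n}.$$
By the choice of $n$, we have $v\neq0$.

Now let $\sigma\notin S_n$. Picture $\sigma\circ g^{\otimes(n+1)}$ as $n+1$ strands, each carrying one copy of $g$. The strand which starts in the last position differs from the strand which ends in the last position. Slide $g$ to the start of the former, and to the end of the latter. This gives
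$$\sigma\circ g^{\otimes(n+1)}=(1\otimes g)\circ h_\sigma\circ(1\otimes g),$$
where $h_\sigma:E_1^{\otimes n}\otimes E_0\to E_0^{\otimes n}\otimes E_1$ is the permutation $\sigma$ with $g$ on the remaining $n-1$ strands. Put $h=-\sum_{\sigma\notin S_n}a_\sigma h_\sigma$. The relation $a\circ g^{\otimes(n+1)}=0$ becomes
\begin{equation}\label{regular}
v\otimes g=(1\otimes g)\circ h\circ(1\otimes g).
\end{equation}

Let $W=(X_0^{\otimes n})^*\otimes X_1^{\otimes n}$. By duality, $v$ corresponds to a nonzero morphism $u:W\to A$, and $h$ corresponds to an $A$-linear map $h':W\otimes E_0\to E_1$. Equation (\ref{regular}) says that multiplication by $u$ and $g\circ h'$, two maps $W\otimes E_0\to E_0$, agree on the image $W\otimes J$ of $1_W\otimes g$. So we can take $r=g\circ h'$, which has values in $J$.
\end{proof}

Now let $A$ be a domain. Call an $A$-module {\it torsion} if each of its finite subobjects is annihilated by some nonzero subobject of $A$. The annihilating subobject can be taken to be finite. Since $A$ is a domain, the torsion modules are closed under submodules, quotients, extensions and direct sums, and $A$ has no nonzero torsion submodule. If $M$ is torsion, so is $M\otimes_AN$ for every $N$, since it is a quotient of a sum of modules $M\otimes Y$ with $Y$ finite.

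\begin{lem}\label{flat}
Let $A$ be a domain in a tensor category of moderate growth. For every monomorphism $M'\to M$ of $A$-modules and every $A$-module $N$, the kernel of $N\otimes_AM'\to N\otimes_AM$ is torsion.
\end{lem}

\begin{proof}
Every module is a filtered colimit of cokernels of maps between finite free modules, and filtered colimits are exact. So we can assume $N=\coker g$, in the notation of Lemma \ref{kill}. Put $M''=M/M'$. The functor $E_0\otimes_A-$ is exact. By the snake lemma, the kernel in question is therefore a quotient of
$$Z=\ker(\iota\otimes1:J\otimes_AM''\to E_0\otimes_AM'').$$
Multiplication by $u$ on $J\otimes_AM''$ equals $(r\otimes1)\circ(1_W\otimes\iota\otimes1)$. Hence the nonzero subobject $u(W)$ of $A$ annihilates $Z$.
\end{proof}

Let $Q$ be the functor from $A$-modules to their Serre quotient $\cQ$ by the torsion modules \cite[Ch.~III]{Ga}. The module $A$ is not torsion, while $A/I$ is torsion for each nonzero ideal $I$. So $Q(A)$ is simple. Its endomorphism ring is the division algebra
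$$K(A)=\varinjlim_{I\neq0}\Hom_A(I,A).$$

\begin{prop}\label{generic}
Let $A$ be a domain in a tensor category $\cC$ of moderate growth, and assume $K(A)=k$. Then there are a tensor category $\cC(A)\subseteq\cQ$ and a tensor functor
$$\Phi:\cC\to\cC(A),\qquad\Phi(X)=Q(X\otimes A).$$
The natural map $\Hom(X,A)\to\Hom(\Phi(X),\one)$ is injective, for all $X\in\cC$.
\end{prop}

\begin{proof}
The category $\cQ$ is obtained by inverting the morphisms with torsion kernel and cokernel. Such a morphism is an epimorphism with torsion kernel followed by a monomorphism with torsion cokernel. By right exactness and Lemma \ref{flat}, this class of morphisms is stable under $N\otimes_A-$. So $\cQ$ inherits a symmetric monoidal structure for which $Q$ is monoidal. Every short exact sequence in $\cQ$ is isomorphic to the image of one of $A$-modules. Thus, by Lemma \ref{flat} again, the tensor product of $\cQ$ is exact.

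By Lemma \ref{dual}, the dualizable objects of $\cQ$ form an abelian rigid monoidal subcategory $\cQ^d$, with exact inclusion. Its unit is simple, with endomorphism ring $k$. The functor $\Phi$ is exact and symmetric monoidal, and so has values in $\cQ^d$. Let $\cC(A)$ consist of the subquotients, taken in $\cQ^d$, of the objects $\Phi(X)$. It is essentially small, and it is closed under sums, tensor products, duals and subquotients. An element of $kS_n$ which kills $X^{\otimes n}$ also kills $\Phi(X)^{\otimes n}$. By Lemma \ref{length}(a),(b), each $\Phi(X)$ therefore has finite length in $\cQ^d$. So $\cC(A)$ is a tensor category.

Finally, a map $X\otimes A\to A$ which is killed by $Q$ has torsion image, and hence is zero.
\end{proof}

\medskip
{\it From here through Theorem \ref{unique}, $\cD$ is an incompressible category of moderate growth.}
\medskip

\begin{cor}\label{point}
If $A$ is a domain in $\cD$ with $K(A)=k$, then $A=\one$. In particular, this holds if $A$ is simple and $\Gamma(A)=k$.
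\end{cor}

\begin{proof}
The functor $\Phi$ is an embedding. So the composite $\Hom(X,\one)\to\Hom(X,A)\hookrightarrow\Hom(\Phi(X),\one)$ is bijective, for all $X\in\cD$. Hence the first map is bijective, and $A=\one$. A simple algebra is a domain with $K(A)=\Hom_A(A,A)=\Gamma(A)$.
\end{proof}

In general $K(A)$ is transcendental over $k$. The next two lemmas find enough domains for which it is not. The first uses a closed point of projective space, and this is where closure under subobjects, in the definition of an embedding, is needed.

\begin{lem}\label{simple}
If $L\in\cD$ is simple and $\Sym^nL\neq0$ for all $n$, then $L\cong\one$.
\end{lem}

\begin{proof}
Let $\cD^{\mathbb Z}$ be the tensor category of finitely supported $\mathbb Z$-graded objects of $\cD$, with no signs in the symmetry. It has moderate growth. Algebras, ideals and morphisms in it are graded ones. Let $\chi$ be the object $\one$ placed in degree $1$.

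Each $\Sym^nL$ has finite length. So Zorn's lemma gives a graded ideal which is maximal subject to the quotient $A$ of $\Sym L$ having $A_n\neq0$ for all $n\geq0$. Then $A$ is generated by $A_1=L$. By maximality, every nonzero graded ideal of $A$ contains some $A_n$, and hence contains $A_{\geq n}$. Since $A_nA_m=A_{n+m}\neq0$, the algebra $A$ is a domain in $\cD^{\mathbb Z}$.

We compute $K(A)$ in $\cD^{\mathbb Z}$. Each element is represented by an $A$-linear map $A_{\geq n}\to A$ which preserves degrees, i.e., by a graded endomorphism of $A_{\geq n}$. Such an endomorphism is determined by its restriction to $A_n$. So it lies in a finite dimensional algebra. Thus the division algebra $K(A)$ is algebraic over $k$, and $K(A)=k$.

Proposition \ref{generic} now gives $\Phi:\cD^{\mathbb Z}\to\cD^{\mathbb Z}(A)$. Its restriction to $\cD$, placed in degree $0$, is an embedding. So $\Phi(L)$ is simple. The inclusion $L\otimes\chi=A_1\subseteq A$ yields a nonzero morphism $\Phi(L)\to\Phi(\chi)^*$. The target is invertible, hence simple, so this is an isomorphism. As $\Phi$ is faithful and exact, it follows that $L$ is invertible and that the symmetry of $L\otimes L$ is the identity. Hence $\Sym L=\bigoplus_{n\geq0}L^{\otimes n}$.

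Now forget the grading. Suppose the simple objects $L^{\otimes n}$ are pairwise non-isomorphic. Then every ideal of $\Sym L$ is graded, and every morphism from an ideal to $\Sym L$ preserves degrees. As above, $\Sym L$ is then a domain in $\cD$ with $K(\Sym L)=k$. This contradicts Corollary \ref{point}.

So $L$ has finite order $m$. Choose an isomorphism $z:\one\to L^{\otimes m}\subseteq\Sym L$, and put
$$B=(\Sym L)/(z-1)\cong\one\oplus L\oplus\cdots\oplus L^{\otimes(m-1)}.$$
The summands are pairwise non-isomorphic. So $\Gamma(B)=k$, and a nonzero ideal contains some $L^{\otimes i}$. It then contains $L^{\otimes i}\cdot L^{\otimes(m-i)}=\one$. Thus $B$ is simple, and Corollary \ref{point} gives $m=1$.
\end{proof}

Part (b) of the next lemma is proved by a variant of Quillen's argument \cite{Qu}.

\begin{lem}\label{null}
Let $B$ be a finitely generated algebra in $\cD$.

(a) $B$ is noetherian.

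(b) If $B\neq0$, there is an algebra homomorphism $B\to\one$.
\end{lem}

\begin{proof}
Let $X$ be a finite subobject generating $B$. Choose a composition series $0=X_0\subset\cdots\subset X_s=X$, with factors $L_i=X_i/X_{i-1}$. Let $R\subseteq\Gamma(B)$ be any finitely generated subalgebra. Define an exhaustive algebra filtration $R=B_0\subseteq B_1\subseteq\cdots$ by
$$B_w=\sum_{i_1+\cdots+i_d\leq w}R\,X_{i_1}\cdots X_{i_d}.$$
The associated graded algebra $\operatorname{gr}B$ is generated over $R$ by the images of the maps $L_i\to B_i/B_{i-1}$. So it is a quotient of $R\otimes\bigotimes_i\Sym L_i$. By Lemma \ref{simple}, this algebra has the form $R'\otimes Y$, where $R'$ is a polynomial ring over $R$ and $Y$ is finite.

For $L$ simple, the $R'$-submodules of $R'\otimes L$ are the $\mathfrak a\otimes L$, with $\mathfrak a$ an ideal of $R'$. Hence $R'\otimes Y$ is a noetherian $R'$-module. So $\operatorname{gr}B$ is noetherian, and therefore $B$ is noetherian. This proves (a).

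For (b), we divide by a maximal ideal and assume that $B$ is simple. Then $\Gamma(B)=\End_B(B)$ is a field. By Corollary \ref{point}, it is enough to show $\Gamma(B)=k$. If not, choose a transcendental $t\in\Gamma(B)$, and take $R=k[t]$ above. For $c\in k$, the kernels of $t-c$ on $\operatorname{gr}B$ are ideals, and their sum is direct. As $\operatorname{gr}B$ is noetherian and $k$ is infinite, one of these kernels is zero. For that $c$, multiplication by $t-c$ is injective on each $B_w/B_{w-1}$, and so on $B/B_0$. But $(t-c)^{-1}$ has nonzero image in $\Gamma(B/B_0)$, and this image is killed by $t-c$. This is a contradiction.
\end{proof}

\begin{thm}\label{nilpotent}
(a) $\cD$ is maximally nilpotent.

(b) Every finitely generated algebra $B$ in $\cD$ has a nilpotent ideal $N$ such that $B_\red:=B/N$ is an ordinary, reduced, finitely generated $k$-algebra.

(c) $\cD$ is geometrically reductive.
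\end{thm}

\begin{proof}
The condition on simple objects in (a) is Lemma \ref{simple}. Let $z:\one\to X$ satisfy $z^n\neq0$ in $\Sym^nX$, for all $n$. The algebra $(\Sym X)/(z-1)$ is the colimit of the $\Sym^nX$ under multiplication by $z$, so it is nonzero. By Lemma \ref{null}(b), it maps to $\one$. The resulting map $X\to\one$ splits $z$. This proves (a).

Next, every domain in $\cD$ is ordinary. Indeed, let $Y$ be a nonzero finite subobject of a domain, and let $L\subseteq Y$ be simple. No power of $L$ vanishes in the domain. So (a) shows that $L\cong\one$ and that $L$ is a direct summand of $Y$. By induction on length, $Y$ is a sum of copies of $\one$.

Call an ideal prime if the quotient is a domain. Since $B$ is noetherian, the usual maximal counterexample argument shows that every ideal contains a finite product of prime ideals. Write $0=\mathfrak p_1\cdots\mathfrak p_s$, and put $N=\bigcap\mathfrak p_i$. Then $N$ is nilpotent, and $B/N$ embeds in the ordinary reduced algebra $\prod B/\mathfrak p_i$. This proves (b). Note that every homomorphism from $B$ to an ordinary reduced algebra factors through $B_\red$.

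If $p=0$, then $\cD$ embeds in super vector spaces by \cite{De2}, and (c) is clear. Let $p>0$. A nonzero map $X\to\one$ gives a graded surjection $B=\Sym X\to k[t]$, which factors through $B_\red$. Lift $t$ to the ordinary algebra $B_\red$. By Lemma \ref{lift}, a power $t^q$ then lifts to $\Gamma(B)$. The component of this lift in degree $q$ splits $\Sym^qX\to\one$.
\end{proof}

Let $F:\cT\to\cD$ be a tensor functor, with $\cT$ finitely generated. On ordinary reduced algebras, the group functor $R\mapsto\Aut(F\otimes R)$ is represented by $O(F,F)_\red$, by \S\ref{functors} and Theorem \ref{nilpotent}(b). So $\Aut(F)$ is a linear algebraic group. Restriction to a finitely generated tensor subcategory is a homomorphism of algebraic groups.

\begin{thm}\label{unique}
$\cD$ is subterminal.
\end{thm}

The passage from nilpotence to subterminality follows the plan of \cite{CEO2}. We give it in full, since $\cD$ need not be finite.

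\begin{proof}
Let $F,G:\cT\to\cD$ be tensor functors. Write $\cT$ as the directed union of its finitely generated tensor subcategories $\cT_\alpha$, and let $F_\alpha,G_\alpha$ be the restrictions. By Lemmas \ref{coend} and \ref{null}(b), $O(F_\alpha,G_\alpha)$ has a homomorphism to $\one$. So the set $I_\alpha$ of isomorphisms $F_\alpha\to G_\alpha$ is not empty. It is a principal homogeneous space for the algebraic group $\Aut(F_\alpha)$. We must show that $\varprojlim I_\alpha\neq\emptyset$.

Consider the family consisting of the empty set and the orbits in $I_\alpha$ of closed subgroups. It is closed under intersections and satisfies the descending chain condition. Fibres of the transition maps belong to these families. So do images of members, because homomorphisms of algebraic groups carry closed subgroups onto closed subgroups. Under these conditions an inverse limit of non-empty sets is non-empty \cite[III, \S7.4, Th.~1]{Bo}.
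\end{proof}

We now construct $\cV$. A finitely generated tensor category has a skeleton of cardinality at most that of $k$. So there is a set of representatives for the finitely generated tensor categories of moderate growth. The directed union of their finite Deligne products is a tensor category of moderate growth. By Theorem \ref{compress}, it has a tensor functor to an incompressible category of moderate growth. Fix one, and call it $\cV$.

\begin{lem}\label{terminal}
Every tensor category $\cC$ of moderate growth has a tensor functor to $\cV$, unique up to isomorphism.
\end{lem}

\begin{proof}
Uniqueness is Theorem \ref{unique}. Existence holds by construction if $\cC$ is finitely generated. In general, choose a tensor functor $\cC\boxtimes\cV\to\cD$, with $\cD$ incompressible of moderate growth. It identifies $\cV$ with a tensor subcategory of $\cD$. Let $\cC_\alpha\subseteq\cC$ be finitely generated. By Theorem \ref{unique}, the functor $\cC_\alpha\to\cD$ is isomorphic to one which factors through $\cV$. So all objects of $\cC$ are carried into $\cV$.
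\end{proof}

\begin{thm}\label{equivalent}
The following conditions on a tensor category $\cD$ of moderate growth are equivalent:

(1) $\cD$ is incompressible;

(2) $\cD$ is equivalent to a tensor subcategory of $\cV$;

(3) $\cD$ is subterminal and Bezrukavnikov.
\end{thm}

\begin{proof}
Lemma \ref{terminal} gives (1) $\implies$ (2).

Assume (2). Then $\cD$ is subterminal, because $\cV$ is. Let $F:\cT\to\cD$ be a tensor functor, and let $\pi:\cT\to\cT'$ be a quotient. Since $F$ does not decrease lengths, $\cT$ has moderate growth. So does $\cT'$, by Lemma \ref{length}(c). Lemma \ref{terminal} gives $G:\cT'\to\cV$, and shows that $G\pi\cong F$. Each $G(Y)$ is therefore a subquotient of some $F(X)$, and lies in $\cD$. This proves (3).

The implication (3) $\implies$ (1) is observed in \cite{CEO2}; here is the argument. Let $F:\cD\to\cT$ be a tensor functor. Replace $\cT$ by the tensor subcategory of subquotients of the objects $F(X)$. By (3), there is $G:\cT\to\cD$ with $GF\cong\operatorname{Id}$. As $G$ is faithful and exact, $F$ is full and takes simple objects to simple objects. A simple subobject of $F(X)$ is then isomorphic to some $F(L)$, so by fullness it comes from a subobject of $X$. By induction on length, so does every subobject of $F(X)$. Thus $F$ is an embedding.
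\end{proof}

\medskip\noindent
\underline{Proof of Theorem \ref{Main}:} Part (a) follows from Theorems \ref{nilpotent} and \ref{equivalent}. It applies to $\Ver_{p^n}$, which is incompressible by \cite{BEO} and is a union of finite tensor categories, hence of moderate growth. Part (b) follows from Lemma \ref{terminal} and Theorem \ref{equivalent}. \qed

\medskip
Each finitely generated tensor category $\cC$ of moderate growth now determines a linear algebraic group $H(\cC)=\Aut(F)$, where $F:\cC\to\cV$ is its tensor functor. In characteristic $p$, this group controls the invariant theory of $\cC$.

We use the theorems of Haboush and Nagata \cite{Ha}, \cite[App.~1]{MFK} in the following form. Let $H$ be a linear algebraic group with reductive identity component, acting rationally on an ordinary finitely generated algebra $S$. Then $S^H$ is finitely generated. If $M$ is a finitely generated $S$-module with a compatible rational action, then $M^H$ is a finitely generated $S^H$-module. Finally, every invariant of an equivariant quotient of $S$ has a positive power which lifts to $S^H$.

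\begin{thm}\label{haboush}
Let $p>0$, and let $\cC$ be a finitely generated tensor category of moderate growth. Assume the identity component of $H=H(\cC)$ is reductive. Then $\cC$ is geometrically reductive, and $\Gamma(A)$ is finitely generated for every finitely generated algebra $A$ in $\cC$.
\end{thm}

\begin{proof}
Put $O=O(F,F)$, $B=F(A)$ and $S=B_\red=B/N$. Thus $O_\red=k[H]$. The coaction $\rho:B\to B\otimes O$ is an algebra homomorphism. By the full faithfulness recalled in \S\ref{functors},
$$\Gamma(A)=\{f\in\Gamma(B)\mid\rho(f)=f\otimes1\}.$$
Since $S\otimes k[H]$ is reduced, the induced map $B\to B\otimes k[H]$ carries $N$ into $N\otimes k[H]$. So $H$ acts rationally on $S$, and compatibly on each $S$-module $M_i=\Gamma(N^i/N^{i+1})$. These modules are finitely generated, because they are subquotients of the noetherian $B$-module $B$.

We claim that each $s\in S^H$ has a positive power in the image of $\Gamma(A)$. By Lemma \ref{lift}, some $s^q$ lifts to $f\in\Gamma(B)$. The element $\rho(f)-f\otimes1$ of the commutative ring $\Gamma(B\otimes O)$ vanishes in $S\otimes k[H]$. The kernel of $B\otimes O\to S\otimes k[H]$ is nilpotent. So, for a large power $q'$ of $p$,
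$$\rho(f^{q'})-f^{q'}\otimes1=(\rho(f)-f\otimes1)^{q'}=0.$$
Hence $f^{q'}\in\Gamma(A)$, which proves the claim.

Apply the claim to a finite set of generators of $S^H$. We obtain a finitely generated subalgebra $R\subseteq\Gamma(A)$ over which $S^H$ is a finite module. The finite filtration of $\Gamma(A)$ by the ideals $\Gamma(A)\cap\Gamma(N^i)$ has quotients which embed in the finite $R$-modules $M_i^H$. So $\Gamma(A)$ is a finite $R$-module, and hence a finitely generated algebra.

Finally, let $X\to\one$ be nonzero, and take $A=\Sym X$. The surjection $A\to k[t]$ induces an equivariant surjection $S\to k[t]$, where $H$ acts trivially on $k[t]$. A positive power of $t$ lifts to $S^H$. By the claim, a further power $t^n$ lifts to $\Gamma(A)$. The component of this lift in degree $n$ splits $\Sym^nX\to\one$.
\end{proof}

\medskip\noindent
\underline{Proof of Theorem \ref{Second}:} The functor $F:\cC\to\cV$ is faithful and exact. So it takes a strictly increasing chain of ideals of $A$ to one of $F(A)$, and (a) follows from Lemma \ref{null}(a). If $\cC$ is finite, then $O(F,F)$ is a finite object by Lemma \ref{coend}. So $H(\cC)$ is a finite group, and (b) follows from Theorem \ref{haboush}. \qed

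\section{Examples and loose ends}

\subsection{The obstruction in familiar cases}
Let $A$ be an ordinary domain, and let $g$ be a matrix of rank $n$ over $A$. In the proof of Lemma \ref{kill}, one can take $a$ to be the antisymmetrizer in $kS_{n+1}$. The image of $u$ is then spanned by the $n\times n$ minors of $g$, and (\ref{regular}) is the expansion of the vanishing minors of size $n+1$ along a row and a column. So the lemma supplies a substitute for minors in categories which have no determinants.

In \cite{PS}, the map used to kill the obstruction is the unit $k\to\End_k(Y)$. This would be too restrictive here. As Parshall and Scott point out \cite[\S4.2]{PS}, the unit splits in characteristic $0$, and so it kills no cohomology of a unipotent group. By contrast, Lemma \ref{kill} allows an arbitrary nonzero map $u$.

\subsection{A compressible example}
Let $\cC$ be the category of finite dimensional rational $SL_2$-modules, and let $L$ be the natural module. Then $A=\Sym L$ is a domain in $\cC^{\mathbb Z}$ with $K(A)=k$. The category $\cC^{\mathbb Z}(A)$ consists of the equivariant vector bundles on $\mathbb P^1$, and $\Phi|_{\cC}$ is restriction to a Borel subgroup. This functor is fully faithful, but $\Phi(L)$ has a one-dimensional quotient. Lemma \ref{simple} runs the same construction in a category where no such quotient can appear.

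\subsection{Characteristic zero}
Theorem \ref{Second}(b) needs $p>0$. Consider the finite tensor category of super vector spaces with an odd operator $d$ of square zero. Let $X$ have an even basis vector $x$ and an odd basis vector $\xi=dx$, and let $X\to\one$ send $x$ to $1$. The even part of $\Sym^nX$ is spanned by $x^n$, and $d(x^n)=nx^{n-1}\xi$. So $\Sym^nX\to\one$ splits exactly when $n=0$ in $k$.

\subsection{What is not proved}
Our arguments do not identify $\cV$. By Theorem \ref{equivalent}, it contains $\Ver_{p^\infty}$, and equality is equivalent to the existence half of the conjecture of \cite{BEO}. We say nothing about incompressible categories of faster than exponential growth, where Lemma \ref{length}(a) is unavailable. Finally, the proof of Lemma \ref{simple} gives no bound for the degree in which $\Sym^nL$ vanishes.

\end{document}
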